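\documentclass[oneside,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lg}{\mathscr{L}}

\title[Convergence to Gibbs measures in two dimensions]{On the convergence of two-dimensional interacting particle systems to the set of Gibbs measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Holley and Stroock proved in 1977 that the stationary measures of a planar stochastic Ising model are Gibbs measures. Their theorem does not say whether the process approaches these measures from an arbitrary initial condition. We show that it does, by combining a time-averaged free energy estimate with a thermodynamic uncertainty relation applied on many scales. In particular, a finite-range stochastic Ising model on $\Z^2$, attractive or not, is ergodic if and only if its Gibbs measure is unique. This answers a question of Liggett in dimension two. The result comes with a rate that is uniform in the initial condition and needs no translation invariance. It extends to conservative and constrained dynamics, to non-reversible dynamics in local balance, and to interactions decaying with a power larger than five.
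\end{abstract}
\maketitle

\section{Introduction}
The subject of this article is the long-time behaviour of Markov processes on $\Omega=\{1,\dots,q\}^{\Z^2}$ with generator
\begin{equation}\label{eq:generator}
\Lg=\sum_{x\in\Z^2}\Lg_x,\qquad \Lg_xg(\eta)=\sum_{\xi}c_x(\eta,\xi)\big[g(\eta^{x,\xi})-g(\eta)\big].
\end{equation}
Here $\eta^{x,\xi}$ arises from $\eta$ by writing the pattern $\xi$ into a block of fixed size around $x$. Let $(P_t)_{t\ge0}$ be the semigroup. In statistical mechanics the rates are usually chosen so that each $\Lg_x$ preserves the Gibbs measures of a given potential $\Phi$. We ask whether the dynamics also finds these measures.

Take for instance the Glauber dynamics of a Potts model or of a spin glass. If several phases coexist, the law at time $t$ need not converge, since ever larger domains of different phases may take turns in covering the origin. The appropriate notion of \emph{convergence to the Gibbs measures} is therefore the following.
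\begin{enumerate}
\item[\textbf{(CG)}] For every initial law $\nu$, every weak limit point of $\nu P_t$ as $t\to\infty$ is a Gibbs measure for $\Phi$.
\end{enumerate}
If the Gibbs measure is unique, \textbf{(CG)} says that the process is ergodic. Whether uniqueness implies ergodicity for stochastic Ising models that are not attractive is a question of Liggett \cite[Chapter IV]{Lig}. Property \textbf{(CG)} itself is the subject of \cite[Question 1]{MT}.

In a finite volume, \textbf{(CG)} follows from the decay of the free energy. In infinite volume there is an unlimited supply of free energy, which can flow towards the origin. For translation-invariant systems and initial laws this flow plays no role, and \textbf{(CG)} goes back to Holley \cite{Hol}; see \cite{Kun,JK23} for non-reversible dynamics. For arbitrary initial laws it is known for attractive systems with a unique Gibbs measure \cite{Lig}, under strong spatial mixing conditions \cite{Mar}, and for positive finite-range rates with a stationary product measure \cite{MT}. It also holds for finite-range stochastic Ising models on $\Z$. There, limit points are stationary by the theorem of Mountford \cite{Mou} and Ram\'irez--Varadhan \cite{RV}, and stationary measures are Gibbs by the theorem of Holley and Stroock \cite{HS}.

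On $\Z^2$ only the second of these two steps has been available. The proof of the first pays for a time shift with the number of jumps in a light cone, and this confines it to one dimension; see the discussion in \cite{JK26}, where it is extended to exponentially decaying interactions. Jahnel and K\"oppl \cite{JK25} averaged the Holley--Stroock argument in time and thereby excluded periodic orbits for reversible planar systems with positive rates. K\"oppl \cite{Kop} did the same for non-reversible systems with a stationary product measure. Time averages, however, do not control the law along a sparse sequence of times. We point out that the first arXiv version of \cite{JK25} announced \textbf{(CG)} for reversible systems in dimensions one and two, with the application to Liggett's question, and that \cite{MT} quotes the paper in this form. The main theorem of the revised version concerns only stationary measures and periodic orbits. We know of no proof of the stronger statement in the literature.

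In this article we prove a two-dimensional version of the Mountford--Ram\'irez--Varadhan theorem for short-range systems in which each $\Lg_x$ preserves the Gibbs measures, and we identify the limit points. This gives \textbf{(CG)} whenever the local updates are irreducible. We need neither reversibility nor positive rates, and we obtain an explicit bound at every large time.

Our starting point is the idea of \cite{Kop}, which builds on \cite{HS,Ram,JK25}. In a time-averaged entropy balance, the bulk term is a sum of Hellinger-type coefficients and the boundary term is controlled by their square roots. In two dimensions the resulting quadratic recursion forces the coefficients to be small. We make this quantitative for orbits that are not periodic. We then show that the same coefficients bound the cost of a time shift. Thus the shift can be paid for with the \emph{entropy lost} in a light cone, which is smaller than the number of jumps by one power of the size of the cone.

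\subsection*{Organisation of the manuscript}
Section \ref{sec:setting} contains the assumptions and results, and Section \ref{sec:outlook} discusses their limits. In Section \ref{sec:strategy} we reduce the main theorem to two propositions. These are proved in Sections \ref{sec:average} and \ref{sec:shift}.

\section{Setting and main results}\label{sec:setting}
We write $|x|$ for the maximum norm on $\Z^2$ and put $\Lambda_r=\{x:|x|\le r\}$ for real $r\ge0$. For $\Lambda\subset\Z^2$ let $\Omega_\Lambda=\{1,\dots,q\}^\Lambda$, and let $\eta_\Lambda$ be the restriction of $\eta\in\Omega$ to $\Lambda$. The notation $\Lambda\Subset\Z^2$ means that $\Lambda$ is finite. The space $\Omega$ carries the product topology, $C(\Omega)$ the supremum norm $\norm{\cdot}$, and the set $\mathcal M_1(\Omega)$ of probability measures the weak topology. The oscillation of a function at the site $y$ is
\[
\delta_yg=\sup\{|g(\eta)-g(\zeta)|:\eta=\zeta\text{ off }y\}.
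\]

\subsection{Gibbs measures and interacting particle systems}
A potential is a family $\Phi=(\Phi_A)_{A\Subset\Z^2}$ of real functions on $\Omega$, where $\Phi_A$ depends only on the spins in $A$. For $\Lambda\Subset\Z^2$ and $\xi\in\Omega_\Lambda$ put
\[
H_\Lambda=\sum_{A\cap\Lambda\ne\emptyset}\Phi_A,\qquad
\gamma_\Lambda(\xi|\eta)=\frac{\exp(-H_\Lambda(\xi\eta_{\Lambda^c}))}{Z_\Lambda(\eta)},
\]
where $Z_\Lambda(\eta)$ is the normalising constant. The set $\mathscr G(\Phi)$ of Gibbs measures consists of the measures with these conditional distributions.

Fix integers $q\ge2$, $R\ge0$ and real numbers $K\ge1$, $a>5$. The block at $x$ is $\Delta_x=x+\Lambda_R$. In \eqref{eq:generator} the sum runs over $\xi\in\Omega_{\Delta_x}$, and $\eta^{x,\xi}=\xi\eta_{\Delta_x^c}$. Given $\eta$, the \emph{local chain} at $x$ is the Markov chain on $\Omega_{\Delta_x}$ that jumps from $\zeta$ to $\xi$ at rate $c_x(\eta^{x,\zeta},\xi)$.

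\medskip
\noindent\textbf{Conditions for the rates and the potential.} We require the following for all $x,y\in\Z^2$, including $x=y$.
\begin{enumerate}[\bfseries (R1)]
\item The functions $c_x(\cdot,\xi)\ge0$ are continuous, and $\sum_\xi\norm{c_x(\cdot,\xi)}\le K$.
\item $\sum_\xi\delta_yc_x(\cdot,\xi)\le K(1+|x-y|)^{-a}$.
\item $\sum_{A\ni x,y}\norm{\Phi_A}\le K(1+|x-y|)^{-a}$.
\item \emph{Local balance:} for every $\eta$, the law $\gamma_{\Delta_x}(\cdot|\eta)$ is invariant for the local chain at $x$.
\end{enumerate}

Uniformly bounded rates and potentials of finite range satisfy \textbf{(R1)}--\textbf{(R3)}. Condition \textbf{(R4)} follows from \emph{detailed balance}, that is, from reversibility of the local chains with respect to $\gamma_{\Delta_x}(\cdot|\eta)$. It therefore covers Glauber and Kawasaki dynamics and kinetically constrained models. A non-reversible example, for $q\ge3$, is the dynamics in which $\eta_x$ jumps to $\eta_x+1$ modulo $q$ at rate $\exp(H_{\{x\}}(\eta))$.

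By \cite[Theorem I.3.9]{Lig}, conditions \textbf{(R1)} and \textbf{(R2)} ensure that \eqref{eq:generator} defines a Feller semigroup, and that the continuous functions with $\sum_y\delta_yg<\infty$ form a core. For $V\Subset\Z^2$ put
\[
V^\circ=\{x:\Delta_x\subset V\},\qquad \Lg^V=\sum_{x\in V^\circ}\Lg_x,\qquad P^V_t=\exp(t\Lg^V).
\]
Then $\norm{P_t^Vg-P_tg}\to0$ as $V\uparrow\Z^2$ for all $g\in C(\Omega)$ and $t\ge0$, by \cite[Corollary I.3.14]{Lig}.

Throughout, $C$ denotes a finite constant that depends only on $q,R,K,a$ and may change from line to line. We put $N=q^{|\Lambda_R|}$ and $\kappa=2K+\log q$. Since $\norm{H_\Lambda}\le K|\Lambda|$, we have
\begin{equation}\label{eq:nonnull}
\gamma_\Lambda(\xi|\eta)\ge e^{-\kappa|\Lambda|}.
\end{equation}

\subsection{Balanced measures and the attractor}
Let $\mathscr S$ be the set of stationary measures. Let $\mathscr A$ be the \emph{attractor}, the set of all limits of sequences $\nu P_{t_n}$ with $\nu\in\mathcal M_1(\Omega)$ and $t_n\to\infty$. In the presence of conservation laws or constraints, the role of the Gibbs measures is taken by the \emph{balanced measures}
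\[
\mathscr B=\{\nu\in\mathcal M_1(\Omega):\nu(\Lg_xg)=0\text{ for all }x\in\Z^2,\ g\in C(\Omega)\}.
\]
Condition \textbf{(R4)} gives the first inclusion in
\begin{equation}\label{eq:inclusions}
\mathscr G(\Phi)\subset\mathscr B\subset\mathscr S\subset\mathscr A .
\end{equation}
The second follows by summing over $x$ for $g$ in the core, and the third is trivial.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Assume \textbf{\upshape(R1)}--\textbf{\upshape(R4)}. Let $t\ge3$ and $z\in\Z^2$, and let $g$ depend only on the spins in $z+\Lambda_{\sqrt t}$. Then
\begin{equation}\label{eq:main}
\sup_{\nu\in\mathcal M_1(\Omega)}|\nu P_t(\Lg_zg)|\le\frac{C\norm g}{\sqrt{\log\log t}}.
\end{equation}
Consequently, every limit of a sequence $\nu_nP_{t_n}$ with $\nu_n\in\mathcal M_1(\Omega)$ and $t_n\to\infty$ is balanced, and
\[
\mathscr A=\mathscr S=\mathscr B .
\]
\end{theorem}

The answer to the question from the introduction is a special case.

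\begin{corollary}\label{cor:main}
Assume \textbf{\upshape(R1)}--\textbf{\upshape(R4)}.
\begin{enumerate}[\upshape(i)]
\item If all local chains are irreducible, then $\mathscr A=\mathscr G(\Phi)$, and the process is ergodic if and only if $|\mathscr G(\Phi)|=1$.
\item If detailed balance holds, then every element of $\mathscr A$ is reversible, even if some rates vanish.
\end{enumerate}
\end{corollary}

Part (i) includes all stochastic Ising models on $\Z^2$ with positive rates whose rates and potential are uniformly bounded and of finite range. For the degenerate rates allowed in part (ii), related results on stationary measures in one dimension can be found in \cite{Blo,MST}.

We give two concrete applications. The critical planar Potts models with $q=3,4$ have a unique Gibbs measure \cite{DST}, so their Glauber dynamics are ergodic. For the planar Ising model every Gibbs measure is a mixture of the plus and minus states $\mu^\pm$ \cite{Aiz,Hig}. Hence, at every positive temperature and in zero field, its Glauber dynamics satisfies $\norm{P_tg-\mu^+(g)}\to0$ for all $g\in C(\Omega)$ that are even under the global spin flip. In other words, no initial configuration can place an interface near the origin at a prescribed late time with non-vanishing probability.

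\section{Outlook}\label{sec:outlook}

\subsection{The dimension and the rate}
Theorem \ref{thm:main} is false on $\Z^d$ for $d\ge3$, as a standard example shows. Take spins $\pm1$ and $\Phi=0$. Let $\Lg_x$ exchange the spins at $x$ and $x+e_i$ at rate one for each $i\le d$, and let $\Lg_0$ also flip the spin at the origin at rate one. For $g=\eta_0+\sum_i\eta_{e_i}$ we have $\Lg_0g=-2\eta_0$. The expected spins solve a discrete heat equation with killing at the origin. Starting from the all-plus configuration we thus get
\[
P_t\Lg_0g=-2\,\mathbb E[e^{-2\ell_t}],
\]
where $\ell_t$ is the time that a simple random walk started at the origin spends there up to time $t$. For $d\ge3$ this does not tend to zero, so $\mathscr A\ne\mathscr B$. For $d=2$ its modulus is at least of order $1/\log t$, so \eqref{eq:main} cannot be improved to a power of $t$. We do not know the optimal rate, nor the optimal condition on $a$.

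\subsection{Beyond local balance}
A Gibbs measure can be stationary for $\Lg$ without being stationary for each $\Lg_x$, see \cite{Kun}. Question 1 of \cite{MT} includes such dynamics, and our theorem does not cover them. We need \textbf{(R4)} to restrict the dynamics to boxes and to decompose the equilibrium flow into short cycles.

\section{Proof strategy}\label{sec:strategy}
From now on we assume \textbf{(R1)}--\textbf{(R4)}. The proof has two independent parts. The first establishes approximate balance on average over a time window. The second shows that the local law hardly changes within such a window.

\subsection{Entropy loss and balance on average}
The following is a quantitative counterpart of the time-averaged principles in \cite{JK25,Kop}. In those works the entropy loss over a period vanishes. Here we only know that the loss in a box is at most proportional to its volume.

\begin{proposition}[Balance on average]\label{prop:average}
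For all $T\ge2$, $z\in\Z^2$, $g\in C(\Omega)$ and $\eta\in\Omega$,
\[
\frac1T\int_0^T|P_s\Lg_zg(\eta)|\,ds\le\frac{C\norm g}{\sqrt{\log T}}.
\]
\end{proposition}

In \cite{Kop} the entropy is that of the marginal in a box. The coefficients then depend on the box, and a product structure is used to compare them. We use the entropy of the box \emph{conditioned on its complement}, for which the coefficients are the same for all boxes.

\subsection{The cost of a time shift}

\begin{proposition}[Time-shift estimate]\label{prop:shift}
Let $t\ge2$, $\tau\ge0$ and $z\in\Z^2$, and let $g$ depend only on the spins in $z+\Lambda_{\sqrt t}$. Then
\[
\norm{P_{t+\tau}g-P_tg}\le\frac{C(1+\tau)\norm g}{\sqrt{\log t}}.
\]
\end{proposition}

The mechanism is as follows. Between the times $t-2u$ and $t-u$, only a box of side of order $u$ matters for the outcome. This box can lose entropy of order at most $u^2$. As a result, prolonging this stage by a time $\sigma$ has a quadratic cost of order $(\sigma/u)^2u^2=\sigma^2$, which does not depend on $u$. We divide $\tau$ equally among $m\asymp\log t$ dyadic stages, at a total cost of order $\tau^2/m$.

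\subsection{Conclusion from the two propositions}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\norm g\le1$ and $G=\Lg_zg$, so that $\norm G\le2K$. We may assume that $t$ is so large that $\sqrt t\ge R$ and $T:=(\log t)^{1/4}\ge2$. Define $\tilde G$ by evaluating $G$ after setting all spins outside $z+\Lambda_{\sqrt t}$ equal to $1$. By \textbf{(R2)} we have $\norm{G-\tilde G}\le C/t$. Proposition \ref{prop:shift} applied to $\tilde G$ therefore gives
\[
\norm{P_{t+s}G-P_tG}\le C(\log t)^{-1/4},\qquad 0\le s\le T .
\]
Since $P_t$ is a contraction, Proposition \ref{prop:average} yields
\[
\norm{P_tG}\le\Big\lVert P_t\,\frac1T\int_0^TP_sG\,ds\Big\rVert+\frac{C}{(\log t)^{1/4}}\le\frac C{\sqrt{\log\log t}} .
\]
This is \eqref{eq:main}. The function $\Lg_zg$ is continuous, so every limit $\nu$ of a sequence $\nu_nP_{t_n}$ satisfies $\nu(\Lg_zg)=0$ for local $g$. Local functions are dense and $\Lg_z$ is bounded, so $\nu\in\mathscr B$. Now use \eqref{eq:inclusions}.
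\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $\nu\in\mathscr A=\mathscr B$. Apply $\nu(\Lg_xg)=0$ to products of a function of $\eta_{\Delta_x}$ and a local function of $\eta_{\Delta_x^c}$. This shows that the conditional law of $\eta_{\Delta_x}$ given $\eta_{\Delta_x^c}$ is almost surely invariant for the local chain.

In case (i) this law must be $\gamma_{\Delta_x}(\cdot|\eta)$. So $\nu$ has the single-site conditional distributions $\gamma_{\{x\}}$, which implies $\nu\in\mathscr G(\Phi)$ by \cite[Theorem 1.33]{Geo}. If the Gibbs measure is unique, then $\nu P_t$ converges to it for every initial law, by compactness. Otherwise there are several stationary measures.

In case (ii) the conditional law is a multiple of $\gamma_{\Delta_x}(\cdot|\eta)$ on each communicating class, so it is reversible for the local chain. Thus every $\Lg_x$ is symmetric in $L^2(\nu)$. Hence $\Lg$ is symmetric on the core, and $\nu$ is reversible by \cite[Proposition II.5.3]{Lig}.
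\end{proof}

The assumptions are preserved when the whole system is translated, so it suffices to prove both propositions for $z=0$.

\section{Proof of balance on average}\label{sec:average}
Fix $V\Subset\Z^2$ and $\omega\in\Omega$, and identify $\Omega_V$ with the set of configurations that equal $\omega$ outside $V$. In this section, sums over $\eta$ run over this finite set. Put $\pi=\gamma_V(\cdot|\omega)$. By \textbf{(R4)} and the consistency of the kernels $\gamma$,
\begin{equation}\label{eq:invariance}
\pi(\Lg_xg)=0\qquad\text{for all }x\in V^\circ\text{ and all }g .
\end{equation}
For a strictly positive probability vector $p=f\pi$ on $\Omega_V$ and $x\in V^\circ$ define
\begin{align*}
\alpha_x(p)&=\sum_{\eta,\xi}\pi(\eta)c_x(\eta,\xi)\Big(\sqrt{f(\eta^{x,\xi})}-\sqrt{f(\eta)}\Big)^2,\\
\Gamma_xg(\eta)&=\sum_\xi c_x(\eta,\xi)\big(g(\eta^{x,\xi})-g(\eta)\big)_+^2 .
\end{align*}
The $\alpha_x$ are the coefficients of \cite{Kop}, weighted by the rates. Note that $\Gamma_x$ contains only the positive parts of the increments. We will use the inequality $\log y\le2(\sqrt y-1)$ in the two forms
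\begin{equation}\label{eq:log}
b\log\frac{b'}b\le b'-b-(\sqrt{b'}-\sqrt b)^2,\qquad
b\Big(\log\frac{b'}b\Big)_+^2\le4(\sqrt{b'}-\sqrt b)^2,\qquad b,b'>0 .
\end{equation}

\subsection{Properties of the $\alpha$-coefficients}
The last inequality in the next lemma is used in both halves of the proof. It comes from a decomposition into cycles, a standard way of obtaining sector conditions, see \cite{KLO}.

\begin{lemma}\label{lem:alpha}
For $x\in V^\circ$ and $g:\Omega_V\to\mathbb R$ we have
\begin{enumerate}[\upshape(i)]
\item $\alpha_x(p)\le2K$,
\item $p(\Lg_x\log f)\le-\alpha_x(p)$,
\item $p(\Lg_xg)\le2N\sqrt{\alpha_x(p)\,p(\Gamma_xg)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use $(\sqrt{b'}-\sqrt b)^2\le2b+(b'-b)$ and $\pi(\Lg_xf)=0$. For (ii), use the first inequality in \eqref{eq:log} and again $\pi(\Lg_xf)=0$.

For (iii), give each directed edge $\eta\to\eta^{x,\xi}\ne\eta$ the flow $\pi(\eta)c_x(\eta,\xi)$. By \eqref{eq:invariance}, inflow equals outflow at every vertex. The flow is therefore a sum of constant flows $w_{\mathcal C}>0$ along simple directed cycles $\mathcal C$. Each cycle has length at most $N$, because its vertices agree outside $\Delta_x$. Write $f_i,g_i$ for the successive values of $f,g$ along a cycle, and $f_*=\min_if_i$. The increments of $g$ sum to zero along the cycle, so
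\begin{align*}
p(\Lg_xg)&=\sum_{\mathcal C}w_{\mathcal C}\sum_i(f_i-f_*)(g_{i+1}-g_i)\\
&\le2\sum_{\mathcal C}w_{\mathcal C}\sum_i\big(\sqrt{f_i}-\sqrt{f_*}\big)\sqrt{f_i}\,(g_{i+1}-g_i)_+ .
\end{align*}
On each cycle, $\sum_i(\sqrt{f_i}-\sqrt{f_*})^2\le N^2\sum_i(\sqrt{f_{i+1}}-\sqrt{f_i})^2$. The Cauchy--Schwarz inequality now gives (iii).
\end{proof}

\subsection{The conditional entropy loss}
Let $\Lambda\subset V$. Write $p(\eta)=\bar p(\eta)\varphi(\eta)$, where $\bar p(\eta)$ is the probability of $\eta_{V\setminus\Lambda}$ and $\varphi(\eta)$ is the conditional probability of $\eta_\Lambda$ given $\eta_{V\setminus\Lambda}$. Put $\psi(\eta)=\gamma_\Lambda(\eta_\Lambda|\eta)$ and
\[
h_\Lambda(p)=p\big(\log(\varphi/\psi)\big),\qquad \rho_\Lambda(x)=\sum_{y\in\Lambda}(1+|x-y|)^{-a}.
\]
The quantity $h_\Lambda(p)$ is an average of relative entropies. Together with \eqref{eq:nonnull} this gives
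\begin{equation}\label{eq:budget}
0\le h_\Lambda(p)\le\kappa|\Lambda| .
\end{equation}
If $p_0$ is strictly positive, then so is $p_s=p_0P_s^V$ for all $s\ge0$.

\begin{lemma}\label{lem:loss}
For every $\Lambda\subset V$,
\[
\frac d{ds}h_\Lambda(p_s)\le-\sum_{x\in\Lambda^\circ}\alpha_x(p_s)+C\sum_{x\in V^\circ\setminus\Lambda^\circ}\sqrt{\rho_\Lambda(x)\,\alpha_x(p_s)} .
\]
\end{lemma}

\begin{proof}
We drop the index $s$. Since $\sum_{\eta_\Lambda}\varphi(\eta)=1$ at all times, the term containing the time derivative of $\varphi$ vanishes. The left-hand side therefore equals
\[
\sum_{x\in V^\circ}p\big(\Lg_x\log(\varphi/\psi)\big).
\]
The function $\log f-\log(\varphi/\psi)$ does not depend on $\eta_\Lambda$. So for $x\in\Lambda^\circ$ the summand equals $p(\Lg_x\log f)$, which is at most $-\alpha_x(p)$.

Now fix $x\in V^\circ\setminus\Lambda^\circ$, and abbreviate $\alpha=\alpha_x(p)$ and $\rho=\rho_\Lambda(x)$. Note that $\rho\le C$. We treat $\psi$ and $\varphi$ separately.

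By \textbf{(R3)}, for $y\in\Delta_x$ we have
\[
\delta_y\log Z_\Lambda\le\delta_yH_\Lambda\le2K\rho_\Lambda(y)\le C\rho .
\]
Hence an update of $\Delta_x$ changes $\log\psi$ by at most $C\rho$. Lemma \ref{lem:alpha}(iii) gives
\[
p\big(\Lg_x(-\log\psi)\big)\le C\rho\sqrt\alpha\le C\sqrt{\rho\alpha}.
\]

It remains to bound $I=p(\Lg_x\log\varphi)$. Write $c=c_x(\eta,\xi)$ and $\varphi'=\varphi(\eta^{x,\xi})$, and set
\[
J=\sum_{\eta,\xi}\bar p\,c\,(\sqrt{\varphi'}-\sqrt\varphi)^2,\qquad W=\sum_{\eta,\xi}\bar p\,c\,(\varphi'-\varphi).
\]
The first inequality in \eqref{eq:log}, and the second combined with Lemma \ref{lem:alpha}(iii), give
\begin{equation}\label{eq:two-bounds}
I\le W-J\qquad\text{and}\qquad I\le4N\sqrt{\alpha J}.
\end{equation}
We claim that $W\le C\rho$. Fix $\eta_{V\setminus\Lambda}$ and $\xi$, and consider the sum over $\eta_\Lambda$.

If $\Delta_x\cap\Lambda=\emptyset$, then both $\varphi$ and $\varphi'$ are probability vectors in $\eta_\Lambda$. Subtracting from $c$ its minimum over $\eta_\Lambda$, we find
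\[
\sum_{\eta_\Lambda}c\,(\varphi'-\varphi)\le\sum_{y\in\Lambda}\delta_yc_x(\cdot,\xi).
\]
So $W\le K\rho$ by \textbf{(R2)}.

If $\Delta_x\cap\Lambda\ne\emptyset$, then $\rho\ge(1+R)^{-a}$. The restriction of $\eta^{x,\xi}$ to $V\setminus\Lambda$ is fixed, and each value of its restriction to $\Lambda$ arises from at most $N$ choices of $\eta_\Lambda$. Thus $\sum_{\eta_\Lambda}\varphi'\le N$, and $W\le KN\le C\rho$. This proves the claim.

If $I>0$, the first bound in \eqref{eq:two-bounds} forces $J\le C\rho$. The second then gives $I\le C\sqrt{\rho\alpha}$.
\end{proof}

\subsection{The time-averaged inequality}
Fix $T\ge2$ and a strictly positive $p_0$. Put
\[
\bar\alpha_x=\frac1T\int_0^T\alpha_x(p_s)\,ds,\qquad F(n)=\sum_{|x|\le n}\bar\alpha_x,
\]
with $\bar\alpha_x=0$ for $x\notin V^\circ$.

\begin{lemma}\label{lem:annulus}
There is a constant $C_1=C_1(q,R,K,a)>0$ such that, for all integers $1\le L\le T$,
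\[
F(L)\le C_1\Big(\frac{L^2}T+L^{-(a-5)/2}\Big)+C_1\sqrt{F(4L)-F(L)} .
\]
\end{lemma}

\begin{proof}
Let $n\ge1$ be an integer and $\Lambda=\Lambda_{n+R}\cap V$, so that $\Lambda^\circ=\Lambda_n\cap V^\circ$. For $|x|=n+\ell$ with $\ell\ge1$ put
\[
w_n(x)=\ell^{-a/2}\min\{\ell,n\},
\]
and put $w_n(x)=0$ for $|x|\le n$. If $|x|=n+\ell$ and $y\in\Lambda$, then $1+|x-y|\ge\ell/(R+1)$. Hence
\[
\rho_\Lambda(x)\le C\min\{\ell^{2-a},n^2\ell^{-a}\}=Cw_n(x)^2 .
\]
Integrate Lemma \ref{lem:loss} over $[0,T]$, and use \eqref{eq:budget} and Jensen's inequality. This gives
\begin{equation}\label{eq:bulk-boundary}
F(n)\le\frac{Cn^2}T+C\sum_xw_n(x)\sqrt{\bar\alpha_x}.
\end{equation}
There are $8(n+\ell)$ sites with $|x|=n+\ell$, so $\sum_xw_n(x)\le16n\sum_\ell\ell^{1-a/2}\le Cn$. Since $\bar\alpha_x\le2K$, we obtain $F(n)\le C(n^2/T+n)$. As $L\le T$, it follows that
\begin{equation}\label{eq:apriori}
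F(n)\le Cn^2/L\qquad\text{for }n\ge L .
\end{equation}

Now average \eqref{eq:bulk-boundary} over $n=L,\dots,2L-1$. The left-hand side is at least $F(L)$. The averaged weight $L^{-1}\sum_{n=L}^{2L-1}w_n(x)$ vanishes for $|x|\le L$. It is at most $C/L$ everywhere, and at most $CL|x|^{-a/2}$ for $|x|>4L$. By Cauchy--Schwarz, the sites with $L<|x|\le4L$ contribute at most $C\sqrt{F(4L)-F(L)}$. For $M=4^iL$ with $i\ge2$, Cauchy--Schwarz and \eqref{eq:apriori} bound the contribution of the sites with $M/4<|x|\le M$ by
\[
CLM^{-a/2}\cdot M\sqrt{F(M)}\le CL^{1/2}M^{2-a/2}.
\]
The sum of these bounds over $i$ is at most $CL^{-(a-5)/2}$.
\end{proof}

\subsection{The recursion}
We now use the telescoping argument of \cite{HS,Kop} on a finite range of scales.

\begin{proof}[Proof of Proposition \ref{prop:average}]
We may assume that $T$ is larger than a constant depending on $q,R,K,a$. Let $V\supset\Delta_0$, and put
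\[
m=\big\lfloor\tfrac1{12}\log_4T\big\rfloor,\qquad y_k=\frac{F(4^k)}{4C_1^2}.
\]
The sequence $(y_k)$ is non-decreasing. We claim that $y_m\le2/m$, and suppose the contrary.

For $L=4^k$ with $m\le k\le3m$, the first term on the right in Lemma \ref{lem:annulus} is at most $C_1(4^{-6m}+2^{-(a-5)m})$. For large $m$ this is less than $4C_1^2/m$, hence less than $F(L)/2$. The lemma therefore gives
\[
y_{k+1}\ge y_k+y_k^2,\qquad m\le k\le3m .
\]
If $y_{2m}<1$, then $1/y_k-1/y_{k+1}\ge1/(1+y_k)>1/2$ for $m\le k<2m$. Summing gives $1/y_m>m/2$, contrary to our supposition. If $y_{2m}\ge1$, then $y_{2m+1}\ge2$, and repeated squaring gives $y_{3m+1}\ge2^{2^m}$. For large $m$ this contradicts the bound $y_{3m+1}\le C\,16^{3m}$ from Lemma \ref{lem:alpha}(i). The claim follows.

Thus $\bar\alpha_0\le F(4^m)\le C/\log T$. Lemma \ref{lem:alpha}(iii) applied to $\pm g$ and Jensen's inequality yield
\[
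\frac1T\int_0^T|p_s(\Lg_0g)|\,ds\le C\norm g\sqrt{\bar\alpha_0}\le\frac{C\norm g}{\sqrt{\log T}} .
\]
The constant does not depend on $V$, $\omega$ or $p_0$. Take $\omega=\eta$, let $p_0$ tend to the point mass at $\eta$, and then let $V\uparrow\Z^2$.
\end{proof}

\section{Proof of the time-shift estimate}\label{sec:shift}

\subsection{An uncertainty relation in finite volume}
The next lemma is a form of the thermodynamic uncertainty relation for relaxation processes, see Koyuk--Seifert \cite{KS} and Liu--Gong--Ueda \cite{LGU}. We need a version for systems in local balance that involves only the loss of relative entropy. It follows from Lemma \ref{lem:alpha} by semigroup interpolation.

\begin{lemma}\label{lem:tur}
For $V\Subset\Z^2$, $t>0$ and $g\in C(\Omega)$ we have, pointwise on $\Omega$,
\[
\big(P_t^V\Lg^Vg\big)^2\le\frac{4N^2\kappa|V|}{t^2}\Big(P_t^V(g^2)-(P_t^Vg)^2\Big).
\]
\end{lemma}

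\begin{proof}
Fix $\omega\in\Omega$ and use the notation of Section \ref{sec:average}, with $p_0$ strictly positive. Let $g_s=P^V_{t-s}g$. Lemma \ref{lem:loss} with $\Lambda=V$ and \eqref{eq:budget} give
\[
\int_0^t\sum_{x\in V^\circ}\alpha_x(p_s)\,ds\le\kappa|V| .
\]
Moreover,
\[
\frac d{ds}p_s(g_s^2)=p_s\big(\Lg^V(g_s^2)-2g_s\Lg^Vg_s\big)\ge\sum_{x\in V^\circ}p_s(\Gamma_xg_s).
\]
The number $p_s(\Lg^Vg_s)$ does not depend on $s$. By Lemma \ref{lem:alpha}(iii) and Cauchy--Schwarz,
\[
t\,p_t(\Lg^Vg)=\int_0^t\sum_{x\in V^\circ}p_s(\Lg_xg_s)\,ds\le2N\sqrt{\kappa|V|}\,\sqrt{p_t(g^2)-p_0(g_0^2)} .
\]
Apply this to $\pm g$ and let $p_0$ tend to the point mass at $\omega$.
\end{proof}

\subsection{A linear light cone}
We use the following graphical construction. For $j\ge0$ put $r_j=2^j(R+1)$ and
\[
b_{x,j}(\eta,\xi)=\min\{c_x(\zeta,\xi):\zeta=\eta\text{ on }x+\Lambda_{r_j}\},\qquad b_{x,-1}=0 .
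\]
By continuity, $b_{x,j}\uparrow c_x$. By \textbf{(R1)} and \textbf{(R2)}, for a suitable $C$,
\[
\sum_\xi(b_{x,j}-b_{x,j-1})(\eta,\xi)\le\lambda_j:=Cr_j^{2-a}.
\]
For each pair $(x,j)$ take an independent Poisson process of rate $\lambda_j$ on $(0,\infty)$. Its points $(x,j,u)$ are called \emph{marks} of \emph{level} $j$ and \emph{age} $u$, and each carries an independent uniform random variable. Applying a mark means using this variable to replace $\eta$ by $\eta^{x,\xi}$ with probability $(b_{x,j}-b_{x,j-1})(\eta,\xi)/\lambda_j$, and to keep $\eta$ with the remaining probability. So a mark reads only the spins in $x+\Lambda_{r_j}$ and writes only into $\Delta_x$. There are finitely many marks with $x\in V^\circ$ and age at most $t$. Applying them from the oldest to the youngest realises $P_t^V$.

A \emph{chain} is a sequence of marks $(x_i,j_i,u_i)_{i\le n}$ with $u_1<\dots<u_n$ and $|x_{i+1}-x_i|\le2r_{j_i}$ for $i<n$. Given $v>0$, let $E_u$ be the event that some chain satisfies
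\[
|x_1|\le u+R,\qquad u_n\le u,\qquad|x_n|>vu .
\]

For finite-range rates the next estimate is classical. The exponent $5$ is the threshold for linear growth in planar long-range first-passage percolation \cite{CD}. We give a direct proof by counting level by level, as is done for greedy lattice animals \cite{CGGK}.

\begin{lemma}\label{lem:cone}
There are $v,\theta>0$, depending only on $q,R,K,a$, such that $\mathbb P(E_u)\le Cu^{-\theta}$ for all $u\ge1$.
\end{lemma}

\begin{proof}
Let $v\ge2(R+1)$ and $D=vu$, so that $u+R\le D/2$. A chain as in $E_u$ satisfies $\sum_i2r_{j_i}>D/2$. Cut it off at the first index $n'$ for which $\sum_{i\le n'}2r_{j_i}>D/2$. Then
\[
|x_1|+\sum_{i<n'}|x_{i+1}-x_i|\le D,\qquad\sum_{i\le n'}r_{j_i}>D/4 .
\]
Let $\varepsilon=(a-5)/6$, define $c_0$ by $c_0\sum_jr_j^{-\varepsilon}=1/4$, and put $M_j=\lceil c_0Dr_j^{-1-\varepsilon}\rceil$. Note that $1\le M_j\le D$. By the second inequality, there is a $j$ such that the shortened chain has at least $M=M_j$ marks of level $j$. By the first, the positions $y_1,\dots,y_M$ of the first $M$ of them satisfy $\sum_i|y_i-y_{i-1}|\le D$, where $y_0=0$.

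The number of sequences in $\Z^2$ with this property is at most
\[
e^M\Big(\sum_{y\in\Z^2}e^{-M|y|/D}\Big)^M\le\Big(\frac{CD^2}{M^2}\Big)^M .
\]
For each sequence, the expected number of $M$-tuples of level-$j$ marks at these positions, with increasing ages in $(0,u]$, is $(\lambda_ju)^M/M!$. Since $M!\ge(M/e)^M$, the probability that such a tuple exists is at most
\[
\Big(\frac{C\lambda_jD^3}{vM_j^3}\Big)^{M_j}\le\Big(\frac{C_2}{v}\,r_j^{-3\varepsilon}\Big)^{M_j},
\]
where $C_2$ does not depend on $v$. Choose $v=\max\{2(R+1),eC_2\}$ and $\theta=\varepsilon/(1+\varepsilon)$. Using $e^{-M}\le M^{-\theta}$, we obtain
\[
\mathbb P(E_u)\le\sum_jr_j^{-3\varepsilon}e^{-M_j}\le CD^{-\theta}\sum_jr_j^{-2\varepsilon}\le Cu^{-\theta}.\qedhere
\]
\end{proof}

\subsection{Distributing the shift over dyadic scales}
As in the one-dimensional arguments of \cite{RV,JK26}, we restrict the dynamics to a shrinking region and spread the time shift along it. Lemma \ref{lem:tur} takes the place of the Girsanov estimate used there.

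\begin{proof}[Proof of Proposition \ref{prop:shift}]
Let $\norm g\le1$ and $r=\sqrt t$. The assertion is trivial if $t<16$ or $\tau>r$, so assume $t\ge16$ and $\tau\le r$. Put $m=\lfloor\log_2r\rfloor-1\ge1$. For $1\le k\le m$ and $\sigma\in[0,\tau]$ define
\[
t_k(\sigma)=2^kr+\frac\sigma m,\qquad s_k(\sigma)=\sum_{i\le k}t_i(\sigma),\qquad u_k=2^{k+1}r,\qquad V_k=\Lambda_{vu_k+R},
\]
with $s_0=0$ and $v$ from Lemma \ref{lem:cone}. Then
\begin{equation}\label{eq:scales}
s_k(\sigma)\le u_k\le t,\qquad s_m(\sigma)=s_m(0)+\sigma,\qquad|V_k|\le Ct_k(\sigma)^2 .
\end{equation}
Let $Q_k=P^{V_k}_{t_k(\sigma)}$ and $U_\sigma=Q_m\cdots Q_1g$.

\medskip
\noindent\emph{Step 1: Restriction to shrinking boxes.} We show that
\begin{equation}\label{eq:restriction}
\norm{P_{s_m(\sigma)}g-U_\sigma}\le Cr^{-\theta}.
\end{equation}
Take a finite $V\supset V_m$ and realise $P^V_{s_m}$ by the marks with $x\in V^\circ$ and age at most $s_m$. The kernel $Q_m\cdots Q_1$ is realised by deleting, for each $k$, the marks with age in $(s_{k-1},s_k]$ and $x\notin V_k^\circ$.

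Going from the youngest mark to the oldest, call a mark \emph{relevant} if its block meets $\Lambda_r$ or meets the box read by a younger relevant mark. Deleting marks that are not relevant does not change what any relevant mark reads, by induction from the oldest to the youngest. Hence it does not change the final spins in $\Lambda_r$.

Every relevant mark is the last element of a chain with $|x_1|\le r+R$. So outside $\bigcup_kE_{u_k}$, a relevant mark with age in $(s_{k-1},s_k]$ has $|x|\le vu_k$ and is not deleted. Therefore
\[
\norm{P^V_{s_m}g-U_\sigma}\le2\sum_{k=1}^m\mathbb P(E_{u_k})\le Cr^{-\theta}.
\]
Letting $V\uparrow\Z^2$ proves \eqref{eq:restriction}.

\medskip
\noindent\emph{Step 2: Differentiation in $\sigma$.} Put $g_0=g$ and $g_k=Q_kg_{k-1}$. Let $\Pi_k=Q_m\cdots Q_{k+1}$, with $\Pi_m$ the identity. The generators $\Lg^{V_k}$ are bounded, so
\[
\partial_\sigma U_\sigma=\frac1m\sum_{k=1}^m\Pi_k\big(Q_k\Lg^{V_k}g_{k-1}\big).
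\]
Apply Jensen's inequality to the average over $k$ and to the Markov operators $\Pi_k$. Then apply Lemma \ref{lem:tur} with the last bound in \eqref{eq:scales}. This gives, pointwise,
\begin{align*}
(\partial_\sigma U_\sigma)^2&\le\frac1m\sum_{k=1}^m\Pi_k\Big[\big(Q_k\Lg^{V_k}g_{k-1}\big)^2\Big]
\le\frac Cm\sum_{k=1}^m\Big[\Pi_{k-1}(g_{k-1}^2)-\Pi_k(g_k^2)\Big]\\
&=\frac Cm\big[\Pi_0(g^2)-g_m^2\big]\le\frac Cm .
\end{align*}
Hence $\norm{U_\tau-U_0}\le C\tau/\sqrt m$.

\medskip
\noindent\emph{Step 3: Conclusion.} By \eqref{eq:scales},
\[
P_{t+\tau}g-P_tg=P_{t-s_m(0)}\big(P_{s_m(\tau)}g-P_{s_m(0)}g\big).
\]
By the first two steps, the norm of this function is at most $C\tau/\sqrt m+Ct^{-\theta/2}$. Since $m\ge C^{-1}\log t$, this is at most $C(1+\tau)/\sqrt{\log t}$.
\end{proof}

\end{document}
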